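\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\fel}{f_{\mathrm{el}}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\clip}{clip}

\title{Gradient Descent Learns ReLU Networks via Electrostatic Screening}
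\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that stochastic gradient descent learns depth two ReLU networks with many hidden nodes under Gaussian inputs in $\R^d$. The target has $k$ hidden nodes, its output weights may have either sign, and its hidden weights need not be close to orthogonal. The learner is a wider depth two ReLU network. All of its parameters are trained at once, with one step size, on the unregularized squared loss, starting from a two-scale random initialization that does not depend on the target. If the target has bounded condition number and $k\le d^{1/20}$, then width $\poly(d)$ and $\poly(d,1/\epsilon)$ samples suffice to reach loss $\epsilon$ and to recover every hidden weight up to sign. Appending noise coordinates to the input removes the restriction on $k$, and gives a quasi-polynomial bound for targets whose hidden weights are only assumed to be separated. The proof is electrostatic. One part of the learner acts as a conductor and screens the long-range part of the ReLU potential. The other nodes then move in a short-range potential, in which the target nodes can be found almost independently.
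\end{abstract}

\section{Introduction}

Can gradient descent on a depth two network learn another depth two network? Panigrahy, Sachdeva and Zhang~\cite{PSZ17} recast this question as one about charged particles. The hidden nodes of the target are fixed protons, those of the learner are moving electrons, and the activation determines the force. They constructed an activation for which the protons of a random target can be found one at a time, in $(d/\epsilon)^{O(d)}$ steps. Their work leaves three things to be done: to treat an activation that is used in practice, to let all nodes move together, and to bound the running time by a polynomial.

For the ReLU, each of these is difficult because the potential has long range. Electrons are first drawn to the average of the protons and collapse there~\cite{LLWW26}. The loss has spurious local minima even for orthonormal targets~\cite{SS18}. Existing global guarantees therefore assume very few target nodes, or orthogonal ones, or use exponential width or a different training algorithm.

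We do all three at once for well-conditioned ReLU targets. The learner is polynomially wider than the target, and its nodes are initialized at two different scales. Training is then ordinary minibatch SGD.

\subsection{Results and Contributions.}

Write the target as $f(x)=\sum_{j=1}^k b_j\sigma(w_j\cdot x)$, where $\sigma$ is the ReLU and the $w_j$ are unit vectors. Say that $f$ has condition number at most $K$ if the Gram matrix of the $w_j$ has its eigenvalues in $[1/K,K]$ and every $|b_j|$ lies in $[1/K,1]$.

\begin{theorem}[informal version of Theorem~\ref{thm:main}]
Fix $K$ and let $d$ be large. For each $\epsilon>0$ there is a random initialization of a depth two ReLU network of width $\poly(d)$ with the following property. For every target with $k\le d^{1/20}$ nodes and condition number at most $K$, SGD on the squared loss reaches loss $\epsilon$ with high probability, using $\poly(d,1/\epsilon)$ samples and steps. It also recovers each $b_j$, and each $w_j$ up to sign.
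\end{theorem}

The width does not depend on $\epsilon$. Training uses no regularizer, projection, restart, skip connection, label preprocessing or change of step size. The formal theorem does not require linear independence, and it tracks the dependence on the target. If independent Gaussian coordinates may be appended to the input, it gives the following.

\begin{theorem}[informal version of Corollary~\ref{cor:all}]
With padded inputs, SGD learns every target of bounded condition number in time $\poly(d,1/\epsilon)$, for all $k\le d$. It learns in time $\exp(\mathrm{polylog}\,d)\,\poly(1/\epsilon)$ every target with $k=\poly(d)$ nodes, weights $1/\poly(d)\le|b_j|\le1$, and angles at least $1/\mathrm{polylog}\,d$ between the lines $\R w_j$.
\end{theorem}

After rescaling, the second class contains with high probability the random weights studied in~\cite{PSZ17}: polynomially many Gaussian hidden weights, and output weights uniform in $[-1,1]$.

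\begin{table}[h]
\centering\small
\begin{tabular}{|p{1.7cm}|p{5.1cm}|p{3.9cm}|p{3.7cm}|}
\hline
Work & Target & Training & Guarantee\\ \hline
\cite{PSZ17} & random; constructed activation & one node at a time & time $(d/\epsilon)^{O(d)}$\\
\cite{LLWW26} & sum of two ReLUs & gradient flow & global convergence\\
\cite{LMZ20} & orthonormal, $b_j>0$ & truncated gradients & polynomial, to an inverse polynomial loss\\
\cite{RNWL25} & orthonormal, $b_j\ge0$; ReLU excluded & SGD & polynomial, for $k\le d^c$\\
\cite{ZG24} & separated ReLUs, any signs, nondegenerate second moment & three stages, one of them a convex program & width exponential in the rank of the target\\
Thm~\ref{thm:main} & well-conditioned ReLUs, any signs & SGD, two-scale start & polynomial, for $k\le d^{1/20}$\\ \hline
\end{tabular}
\caption{Global guarantees for targets with more than one hidden node.}
\end{table}

\subsection{Intuition and Techniques.}

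The ReLU potential between unit vectors is a power series in their inner product $s$. The terms of low degree are responsible for its long range. If all terms of degree below $q$ were deleted, the potential would decay like $s^q$. Separated protons would then have almost disjoint wells, however many protons there are.

We let the network do the deleting. Some nodes start with a large hidden weight and a zero output weight. These nodes barely turn, while their charges adjust very quickly, so together they behave like a \emph{conductor}. With $d^{q-3/2}$ such nodes, the conductor cancels the degrees $0,1,2,\dots,q-2$ of the target, in that order, and has too few nodes to cancel more. The remaining nodes, the \emph{electrons}, start tiny, and they turn much faster than they grow.

The dynamics then has two phases. In the first, the electrons are test charges. We time them so that they begin to move when the lowest surviving degree is $p=q/4$. An electron whose overlap with $w_j$ is a large multiple of $\sqrt{(\log d)/d}$ then falls into the well of $w_j$, and such an overlap has inverse polynomial probability. The combined force of the other protons can be much larger than that of $w_j$. We control it by comparison with a background trajectory, which is an odd Lipschitz function of a Gaussian vector.

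In the second phase the electrons gain charge and interact. Some of them may sit at saddles or at spurious extrema, and we do not locate these. Instead we follow one auxiliary test charge per proton, and bound the distance from every electron to the nearest line through a test charge. This distance grows exponentially at a rate far below the growth rate of a captured electron. So every electron that acquires noticeable charge belongs to one of $k$ point-like clusters. The clusters converge exponentially fast, which avoids the slow convergence usually caused by over-parameterization~\cite{XD23}.

The result has limits. The exponents are very large. The learner is wider than the target, unlike in~\cite{PSZ17}, and neither network has biases. We use the two scales in an essential way, and we prove nothing about a Gaussian initialization with a single scale.

\subsection{Related Work.}

A single ReLU is learned by gradient descent even with over-parameterization~\cite{XD23}. For two ReLUs the landscape and the dynamics were determined recently~\cite{LLWW26}, and a skip connection removes spurious minima for planar targets with nonnegative weights~\cite{ZBGL26}. Local convergence for more nodes is proved in~\cite{ZGJ21}. Mean-field arguments~\cite{CB18} are global but give no polynomial bound on the width.

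Three works are closest to ours. Li, Ma and Zhang~\cite{LMZ20} analyze truncated gradient descent for positive sums of absolute values with orthonormal weights. Ren, Nichani, Wu and Lee~\cite{RNWL25} give sharp rates for SGD on orthonormal targets, for even activations with no Hermite terms of degree at most two. They allow widely varying output weights and need little over-parameterization. Zhou and Ge~\cite{ZG24} allow ReLU targets with signs and correlations. They preprocess the labels, take one large step, solve a convex program, and then anneal a weight decay, at a width exponential in the dimension of the span of the $w_j$. They leave the analysis of simultaneous training between the first and last stage as an open problem. We know of no earlier polynomial guarantee for unmodified SGD updates, from a target-independent start, on ReLU targets with a growing number of correlated nodes.

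Well-conditioned targets can be learned by other means, such as tensor initialization~\cite{ZSJ17} or a redesigned loss~\cite{GLM18}. Positive combinations of ReLUs can now be learned in polynomial time with no conditioning assumption~\cite{DDWZ26,Zhe26}, by purpose-built algorithms. For general signed targets there are super-polynomial lower bounds against correlational statistical queries~\cite{GGJ20,DKKZ20}, so some assumption on the target is to be expected.

Several of our ingredients are known. Random features fit the low-degree part of a function and little else~\cite{GMMM21}. Low-degree terms are removed by hand in~\cite{DLS22}, and high-degree Hermite terms serve as localized test functions in~\cite{ZGJ21,ZG24}. Large weights make nodes lazy~\cite{COB19}. Separated time scales are used in~\cite{MB23}, and nodes of different scales are mixed in~\cite{CAJ23}. Small nodes align before they grow~\cite{MBG18}, and the race between such nodes drives~\cite{LMZ20,RNWL25}. The growth of a small overlap under a high-degree potential is studied in~\cite{BGJ21}, and the conservation of $a^2-|\theta|^2$ in~\cite{DHL18}. What we add is screening to an arbitrary degree by the learner itself, and the two arguments above that handle correlated protons.

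\section{ReLU Networks, Potentials, and Electron-Conductor Dynamics}

\subsection{Preliminaries.}

Inputs are $x\sim\mathcal N(0,I_d)$, and $\cH$ is the corresponding $L^2$ space. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the norm of $\cH$ or an operator norm. Normalize the ReLU as $\sigma(z)=\sqrt2\max(z,0)$, with $\sigma'(0)=0$, and put $\sigma_\theta(x)=\sigma(\theta\cdot x)$. The target, residual and loss are
\[
f=\sum_{j=1}^k b_j\sigma_{w_j},\qquad r=\sum_i a_i\sigma_{\theta_i}-f,\qquad L(\boldsymbol a,\boldsymbol\theta)=\tfrac12\|r\|^2 .
\]
The $w_j$ are unit vectors, $W$ is the matrix with rows $w_j$, and $V$ is their span. Let $\kappa_j=\sign(b_j)$. The \emph{charge} of node $i$ is $a_i|\theta_i|$.

\begin{definition}
Let $K\ge2$ and $0<\delta\le\frac12$. The target is {\bf $(K,\delta)$-regular} if $\|W\|^2\le K$, if $1/K\le|b_j|\le1$ for all $j$, and if $|w_j\cdot w_l|\le1-\delta$ for $j\ne l$.
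\end{definition}

A target with condition number at most $K$ is $(K,1/K)$-regular. The bound $\|W\|^2\le k$ always holds.

The map $\theta\mapsto\sigma_\theta\in\cH$ is $1$-Lipschitz. Away from the origin its derivative is $D\sigma_\theta[z](x)=\sigma'(\theta\cdot x)\,z\cdot x$. For unit vectors $u,v$,
\begin{equation}\label{eq:holder}
\|D\sigma_u\|=1,\qquad D\sigma_u[u]=\sigma_u,\qquad \|D\sigma_u-D\sigma_v\|\le C|u-v|^{1/2}.
\end{equation}
The last bound holds because the two derivatives differ only on a double wedge of angle $\arccos(u\cdot v)$.

The {\bf potential} of $g\in\cH$ is $R_g(\theta)=\langle g,\sigma_\theta\rangle$. It is positively homogeneous, and $|R_g(u)|\le|\nabla R_g(u)|\le\|g\|$ for unit $u$. We write $\|R\|_{C^2}=\sup_{|u|=1}(|\nabla R(u)|+\|\nabla^2R(u)\|)$. For unit vectors, $\langle\sigma_u,\sigma_w\rangle=\Phi(u\cdot w)$, where~\cite{CS09,DFS16}
\[
\Phi(s)=\frac s2+\frac{\sqrt{1-s^2}+s\arcsin s}{\pi}=\sum_{\ell\ge0}c_\ell s^\ell ,
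\]
and $c_\ell s^\ell$ is the contribution of Hermite degree $\ell$. Since $\Phi'(1)=1$ and $\Phi''(s)=1/(\pi\sqrt{1-s^2})$,
\begin{equation}\label{eq:coef}
\sum_\ell \ell c_\ell=1,\qquad c_\ell=0\ \text{ for odd }\ell\ge3,\qquad \frac1{\pi\ell}\le\ell(\ell-1)c_\ell\le1\ \text{ for even }\ell\ge2 .
\end{equation}

\paragraph{Parameters.} Let $C_1\ll C_2\ll C_3$ be large absolute integer constants, and let $J=\delta^{-1}\log(K/\delta)$. Let $p$ be the least even integer that is at least $C_1J$, and put
\[
q=4p,\qquad \rho=e^{-\delta q/12},\qquad m=\lceil d^{\,q-3/2}\rceil,\qquad n=d^{\,q^{C_2}} .
\]
The accuracy parameter is $\alpha$. Except in Corollary~\ref{cor:all}, we assume that $f$ is $(K,\delta)$-regular and
\begin{equation}\label{eq:standing}
d\ge\max\{k^{20},\,q^{C_2q}\},\qquad 0<\alpha\le n^{-C_3}.
\end{equation}

\paragraph{Notation for errors.} The letters $C,c$ denote positive absolute constants. From now on we use three levels of notation, in each of which $C$ is independent of $C_1,C_2,C_3$.
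\begin{itemize}
\item $\lesssim$, $\gtrsim$ and $O_*(\cdot)$ hide a factor $(qK)^C$. Note that $1/\delta\le q$.
\item $O(\cdot)$ and $\Theta(\cdot)$ hide a factor $q^{Cq}$. Note that $K$ and $1/\rho$ are at most $e^q$.
\item $\tO(\cdot)$ hides a factor $(n\log(1/\alpha))^C$.
\end{itemize}
For vectors these are bounds on the norm. For each of the finitely many exponents $c$ that occur, a large $C_1$ makes $O_*(\rho^c)$ as small as we need, a large $C_2$ gives $O(d^{-c})\le\rho^2$, and a large $C_3$ gives $\tO(\alpha^c)\le\alpha^{c/2}$.

\subsection{Electron-Conductor Dynamics}

Algorithm~\ref{alg} uses only $d,K,\delta$ and $\alpha$. The two kinds of nodes differ only in how they are initialized.

\begin{algorithm}[h]
\caption{SGD from a two-scale initialization}\label{alg}
\begin{algorithmic}
\State Draw $v_1,\dots,v_m$ independently and uniformly from $S^{d-1}$. Set $v_{m+i}=-v_i$ for $i\le d$.
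\State {\bf Conductor} ($m+d$ nodes): $a_i=0$ and $\theta_i=v_i/\alpha$.
\State {\bf Electrons} ($n$ nodes): independently, $a_i$ is uniform in $\{\pm\alpha\}$ and $\theta_i\sim\mathcal N(0,\beta^2I_d)$, with $\beta=\alpha^3d^{(3-7p)/2}$.
\State Let $\eta=\alpha^{50}$, and let $T$ be the least multiple of $\eta$ that is at least $\rho^{-1/2}\log(1/\alpha)$.
\For{$T/\eta$ steps}
\State Let $\hat L$ be the empirical loss on $\lceil\alpha^{-100}\rceil$ fresh samples $(x,f(x))$.
\State $(\boldsymbol a,\boldsymbol\theta)\leftarrow(\boldsymbol a,\boldsymbol\theta)-\eta\nabla\hat L(\boldsymbol a,\boldsymbol\theta)$
\EndFor
\end{algorithmic}
\end{algorithm}

We work in continuous time and allow arbitrary small errors in the velocities.

\begin{definition}
An {\bf approximate flow} is a Lipschitz path $(\boldsymbol a(t),\boldsymbol\theta(t))$ that starts at the initialization above and satisfies, for almost every $t$ and every node $i$,
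\[
|\dot a_i+R_r(\theta_i)|\le\alpha^{10},\qquad |\dot\theta_i|\le|a_i|\,\|r\|+\alpha^{10},\qquad |\dot\theta_i+a_i\nabla R_r(\theta_i)|\le\alpha^{10}\ \text{ if }|\theta_i|\ge\alpha^{10}.
\]
\end{definition}

\begin{lemma}\label{lem:sgd}
Place the iterates of Algorithm~\ref{alg} at times $0,\eta,2\eta,\dots$ and interpolate linearly. With probability at least $1-\alpha$ over the samples, this path is an approximate flow until time $T$ or until some $|a_i|$ or $|\theta_i|$ reaches $2/\alpha$, whichever comes first.
\end{lemma}

The proof is in Appendix~\ref{app:sgd}.

\section{Conductors and Screened Potentials}

There are two ways to remove low degrees. Let $T_\nu$ be the orthogonal projection of $\cH$ onto Hermite degrees at least $\nu$. The potential of $T_\nu\sigma_w$ is
\[
\Psi^\nu_w(\theta)=|\theta|\,\varphi_\nu\big(w\cdot\theta/|\theta|\big),\qquad \varphi_\nu(s)=\sum_{\ell\ge\nu}c_\ell s^\ell .
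\]
This is the short-range potential that we want. The conductor, however, acts on spherical harmonics. Let $\Pi_\ell$ project onto the functions whose restriction to each centered sphere is a spherical harmonic of degree $\ell$, and define $\Pi_{\ge\nu}$ and $\Pi_{<\nu}$ by summation. Let $P_\ell$ be the Gegenbauer polynomials of $S^{d-1}$, with $P_\ell(1)=1$, and expand $\Phi=\sum_\ell e_\ell P_\ell$. Then $\langle\Pi_\ell\sigma_w,\sigma_u\rangle=e_\ell P_\ell(u\cdot w)$. Put $F_\nu=\sum_{\ell\ge\nu}e_\ell P_\ell$ and $\omega=2q/\sqrt d$. The first lemma shows that the two truncations are close.

\begin{lemma}\label{lem:pot}
Let $\nu\ge4$ be even, let $u,w,w'$ be unit vectors, and let $s=u\cdot w$.
\begin{enumerate}
\item[(a)] $\Psi^\nu_w$ is $C^2$ away from the origin, and $\nabla\Psi^\nu_w(u)=\varphi_\nu'(s)w-\psi_\nu(s)u$, where $\psi_\nu(s)=s\varphi_\nu'(s)-\varphi_\nu(s)\in[0,|s|^\nu]$. Moreover $|\nabla\Psi^\nu_w(u)|+\|\nabla^2\Psi^\nu_w(u)\|\le4|s|^{\nu-2}$.
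\item[(b)] $\|\Psi^\nu_w-\Psi^\nu_{w'}\|_{C^2}\le\nu^C|w-w'|$.
\item[(c)] If $\nu\le q$, then $|F_\nu^{(i)}(s)-\varphi_\nu^{(i)}(s)|\le\nu^3\omega^2(|s|+\omega)^{\nu-2-i}$ for $i=0,1,2$, and $\|(T_\nu-\Pi_{\ge\nu})D\sigma_u\|=O(d^{-1/2})$.
\end{enumerate}
\end{lemma}

Define $S:\R^{m+d}\to\cH$ by $Sy=\sum_iy_i\sigma_{v_i}$. Let $\hat A=SS^*$ and $A=\E\hat A$. Let $\cP$ be the orthogonal projection onto the range of $S$, and put
\[
\cP^\perp=I-\cP,\qquad \cE=\cP^\perp-T_q,\qquad \tau_0=d^{\,p-q+1}.
\]
A conductor at equilibrium replaces a function $g$ by $\cP^\perp g$, and $\cE$ measures how far this is from ideal screening. The operators $e^{-\tau\hat A}$ describe the approach to equilibrium.

\begin{theorem}[Screening]\label{thm:screen}
With probability at least $1-d^{-c}$ over the $v_i$, the following hold.
\begin{enumerate}
\item[(a)] $\|Sy\|\ge d^{-2q}|y|$ for all $y$, and the range of $S$ contains all linear functions.
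\item[(b)] $\|\cE D\sigma_u\|=O(d^{-1/4})$ for every unit vector $u\in V$.
\item[(c)] $\|R_{\cE g}\|_{C^2}=O(\|\cE g\|)$ for every $g\in\cH$.
\item[(d)] $\|e^{-\tau\hat A}f-e^{-\tau A}f\|\le d^{-p}$ for $0\le\tau\le\tau_0$.
\item[(e)] For each $\tau\ge\tau_0/d$ there are weights $\vartheta_\ell\in[0,1]$, equal to $1$ for $\ell\ge q$, such that
\[
\Big\|e^{-\tau\hat A}f-\sum_{\ell\ge p}\vartheta_\ell(T_\ell-T_{\ell+1})f\Big\|\le d^{-1/20}.
\]
\end{enumerate}
\end{theorem}

Call the initialization {\bf good} if (a)--(e) hold and every electron has $|\theta_i(0)|\le\alpha^3$. By a Gaussian tail bound, this has probability at least $1-d^{-c}$. Let $\fel$ be the part of the learner computed by the electrons. The next lemma says that the conductor nodes, although they are trained like all the others, behave as fixed features.

\begin{lemma}\label{lem:track}
Take an approximate flow from a good initialization, on an interval $[0,t_1]\subseteq[0,T]$ during which all electrons satisfy $|a_i|,|\theta_i|\le2$. On this interval every conductor node moves by $\tO(\alpha)$, we have $\|r\|=\tO(1)$, and
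\begin{equation}\label{eq:track}
r(t)=-e^{-t\hat A/\alpha^2}f+\cP^\perp\fel(t)+\tO(\alpha^2).
\end{equation}
Each electron satisfies $\alpha^2/2\le a_i^2-|\theta_i|^2\le2\alpha^2$, so $a_i$ keeps its sign. Up to time $\alpha$, each electron moves by $\tO(\alpha^2)$.
\end{lemma}

By the last sentence and continuity, the hypothesis on the electrons holds automatically up to time $\alpha$. These three statements are proved in Appendix~\ref{app:screen}.

\section{Convergence Guarantees for the ReLU Potential}

\begin{theorem}\label{thm:main}
Let $f$ be $(K,\delta)$-regular and assume~\eqref{eq:standing}. With probability at least $1-d^{-c}$, the output of Algorithm~\ref{alg} satisfies $L\le\alpha$. Moreover, every electron is within distance $\sqrt\alpha$ of one of the lines $\R w_j$. If each electron is assigned to a nearest line, then for every $j$ the charges assigned to $\R w_j$ sum to within $\sqrt\alpha$ of $b_j$.
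\end{theorem}

To reach loss $\epsilon$, take $\alpha=\min\{\epsilon,n^{-C_3}\}$. The width is then at most $d^{J^C}$, and the number of samples and arithmetic operations is at most $d^{J^C}\epsilon^{-C}$. An electron may end near $-w_j$. Since $\sigma_w-\sigma_{-w}$ is linear, the conductor supplies the difference.

The proof has one lemma for each phase. The first says that every proton captures an electron while the conductor is charging. Define the cap
\[
\cK_j=\{u\in S^{d-1}:\ u\cdot w_j\ge1-\delta/100\}.
\]

\begin{lemma}[Capture]\label{lem:capture}
With probability at least $1-d^{-c}$, the initialization is good and has the following property. For every approximate flow on $[0,\alpha]$ and every $j$, some electron satisfies at time $\alpha$
\[
\sign(a_i)=\kappa_j,\qquad|\theta_i|\ge\alpha^4,\qquad\theta_i/|\theta_i|\in\cK_j .
\]
\end{lemma}

The second lemma says that one such electron per proton is enough, wherever the others may be.

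\begin{lemma}[Neutralization]\label{lem:neutral}
Suppose the initialization is as in Lemma~\ref{lem:capture}, and take an approximate flow on $[0,t_1]\subseteq[0,T]$. Then all electrons satisfy $|a_i|,|\theta_i|<2$ throughout. If $t_1=T$, the conclusions of Theorem~\ref{thm:main} hold at time $T$.
\end{lemma}

The two lemmas are proved in Appendices~\ref{app:capture} and~\ref{app:neutral}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume the events of Lemmas~\ref{lem:sgd} and~\ref{lem:capture}. Let $t_1$ be the first time at which some $|a_i|$ or $|\theta_i|$ reaches $2/\alpha$, or $T$ if there is no such time. The interpolated iterates form an approximate flow on $[0,t_1]$. By Lemma~\ref{lem:neutral}, the parameters of the electrons stay below $2$. By Lemma~\ref{lem:track}, the conductor nodes then move by only $\tO(\alpha)$. No parameter reaches $2/\alpha$, so $t_1=T$, and Lemma~\ref{lem:neutral} gives the result.
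\end{proof}

\subsection{Targets of Arbitrary Width}

\begin{corollary}\label{cor:all}
Let $f$ be $(K,\delta)$-regular, with any $k$ and $d$, and let $0<\epsilon<1$. Append independent standard Gaussian coordinates to each input so that the dimension becomes $d'=\max\{d,k^{20},q^{C_2q}\}$. Then Algorithm~\ref{alg} in dimension $d'$, with a suitable $\alpha$, reaches loss at most $\epsilon$ with probability at least $1-(d')^{-c}$. Its width is at most $(2dk)^{J^C}$, and it uses at most $(2dk)^{J^C}\epsilon^{-C}$ samples and arithmetic operations.
\end{corollary}

\begin{proof}
Extending each $w_j$ by zeros preserves the labels and the regularity of $f$. Apply Theorem~\ref{thm:main} in dimension $d'$, and note that $d'\le(2dk)^{J^C}$.
\end{proof}

For bounded $K$ and $1/\delta$ the bound is polynomial. This includes linearly dependent targets, such as a constant multiple of $d$ random unit vectors with output weights $\pm1$. For a general separated target we may take $K=\max\{2,k,1/\min_j|b_j|\}$. Then $J$ is polylogarithmic in $d$ whenever $K$ is polynomial and $1/\delta$ is polylogarithmic, which gives the quasi-polynomial bound.

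\appendix

\section{Electron-Conductor Dynamics}\label{app:sgd}

\begin{proof}[Proof of Lemma~\ref{lem:sgd}]
The number of nodes, $d$, $k$ and $T$ are all at most $1/\alpha$. At an iterate with all $|a_i|,|\theta_i|\le2/\alpha$, the residual has $L^4$ norm at most $C\alpha^{-3}$. The one-sample gradient for node $i$ is $r(x)\big(\sigma(\theta_i\cdot x),\,a_i\sigma'(\theta_i\cdot x)x\big)$, so its second moment is at most $\alpha^{-10}$. Its mean is $(R_r(\theta_i),a_i\nabla R_r(\theta_i))$ if $\theta_i\neq0$, and zero otherwise. By Chebyshev's inequality, the batch average is within $\alpha^{10}/2$ of the mean except with probability $4\alpha^{70}$. Take a union bound over at most $\alpha^{-52}$ pairs of a step and a node.

On this event each node moves by at most $2\alpha^{45}$ during a step. Hence $r$ changes by at most $C\alpha^{43}$, while $R_r(\theta_i)$ and $|a_i|\|r\|$ change by at most $C\alpha^{42}$. If $|\theta_i|\ge\alpha^{10}$ at some time in the step, the direction of $\theta_i$ changes by at most $C\alpha^{35}$. By~\eqref{eq:holder}, $a_i\nabla R_r(\theta_i)$ then changes by at most $C\alpha^{-4}\alpha^{35/2}$. All these changes are below $\alpha^{10}/2$.
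\end{proof}

\section{Screened Potentials}\label{app:screen}

\subsection{Potential Calculations}

\begin{proof}[Proof of Lemma~\ref{lem:pot}]
(a), (b). Put $w_\perp=w-su$. Differentiation gives the formula for the gradient, and
\[
\nabla^2\Psi_w^\nu(u)=\varphi_\nu''(s)\,w_\perp w_\perp^T-\psi_\nu(s)(I-uu^T).
\]
Only even powers occur in $\varphi_\nu$. So~\eqref{eq:coef} gives $0\le\psi_\nu(s)\le s\varphi_\nu'(s)$ and
\begin{equation}\label{eq:phi}
\varphi_\nu(s)\le|s|^\nu,\qquad|\varphi_\nu'(s)|\le|s|^{\nu-1},\qquad(1-s^2)\varphi_\nu''(s)\le|s|^{\nu-2}.
\end{equation}
Since $|w_\perp|^2=1-s^2$, the bound in (a) follows. For the full potential $R_{\sigma_w}$, the gradient and Hessian at $u$ are
\[
\Big(1-\frac{\arccos s}\pi\Big)w+\frac{|w_\perp|}\pi u,\qquad
\frac1\pi\Big(\frac{w_\perp w_\perp^T}{|w_\perp|}+|w_\perp|(I-uu^T)\Big).
\]
Both extend to $C$-Lipschitz functions of $(u,w)$. The difference $\Phi-\varphi_\nu$ is a polynomial of degree below $\nu$ whose coefficients are nonnegative and sum to at most $1$. This gives (b) and the $C^2$ regularity.

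(c). The Gegenbauer recurrence is
\[
sP_\ell=(1-\pi_\ell)P_{\ell+1}+\pi_\ell P_{\ell-1},\qquad \pi_\ell=\frac{\ell}{2\ell+d-2}\le\frac\ell d .
\]
For $\ell\le q$ it shows that the leading coefficient of $P_\ell$ is at most $2$. The roots of $P_\ell$ are the eigenvalues of a symmetric tridiagonal matrix with zero diagonal and entries at most $\sqrt{\ell/d}$, so they lie in $[-\omega,\omega]$. Hence
\begin{equation}\label{eq:geg}
|P_\ell^{(i)}(s)|\le2\ell^i(|s|+\omega)^{\ell-i}\qquad(0\le i\le\ell\le q).
\end{equation}
Consider the walk on the nonnegative integers that starts at $0$ and, from level $\ell$, steps down with probability $\pi_\ell$ and up otherwise. By the recurrence, the coefficient of $P_\ell$ in $s^h$ is the probability that the walk is at $\ell$ after $h$ steps. In particular
\begin{equation}\label{eq:e}
c_\ell/2\le e_\ell\le1\ \text{ for }\ell\le q,\qquad e_\ell=0\ \text{ for odd }\ell\ge3 .
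\end{equation}
Because $\Phi-\varphi_\nu$ has degree below $\nu$, the function $G=\varphi_\nu-F_\nu$ is the part of the Gegenbauer expansion of $\varphi_\nu$ of degree below $\nu$. Write $G=\sum g_\ell P_\ell$, summed over even $\ell\le\nu-2$. If the walk is at $\ell$ after $h\ge\nu$ steps, then at least $(\nu-\ell)/2$ of its last $\nu$ steps went down, each from a level below $2\nu$. A union bound over these steps, with $\sum_h c_h=1$, gives $0\le g_\ell\le(2\nu^2/d)^{(\nu-\ell)/2}\le\omega^{\nu-\ell}$. With~\eqref{eq:geg}, this proves the first claim.

A polynomial of degree below $\nu$ lies in the range of $\Pi_{<\nu}$. So $T_\nu-\Pi_{\ge\nu}$ is an orthogonal projection, and $\langle(T_\nu-\Pi_{\ge\nu})\sigma_u,\sigma_w\rangle=G(u\cdot w)$. The squared norm of $(T_\nu-\Pi_{\ge\nu})D\sigma_u[z]$ is therefore $G(1)$ for $z=u$, and $G'(1)$ for a unit vector $z\perp u$. Both are $O(1/d)$.
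\end{proof}

\subsection{Proof of the Screening Theorem}

Let $N_\ell$ be the dimension of the spherical harmonics of degree $\ell$. It increases with $\ell$, and $N_\ell=\Theta(d^\ell)$ for $\ell\le q$. Let $\cH_\ell$ be the span of the functions $\Pi_\ell\sigma_u$. It has dimension $N_\ell$ if $e_\ell>0$, and is zero otherwise. By the Funk--Hecke formula, $A=(m+d)\,\E_v[\sigma_v\otimes\sigma_v]$ acts on $\cH_\ell$ as the scalar $\gamma_\ell=(m+d)e_\ell/N_\ell$. By~\eqref{eq:coef} and~\eqref{eq:e},
\begin{equation}\label{eq:gamma}
\gamma_\ell=\Theta(d^{\,q-\ell-3/2})\ \text{ if }\ell\le q\text{ and }e_\ell>0,\qquad
\gamma_\ell=O(d^{\,q-\nu-3/2})\ \text{ if }\ell\ge\nu\text{ and }\nu\le q .
\end{equation}

\begin{fact}[Matrix Chernoff bound~\cite{Tro12}]\label{fact:tropp}
Let $M$ be a sum of independent positive semidefinite $N\times N$ matrices of norm at most $1$, and let $\mu_-,\mu_+$ be the extreme eigenvalues of $\E M$. Then $\Pr[\lambda_{\min}(M)\le\mu_-/2]\le Ne^{-\mu_-/8}$, and $\Pr[\lambda_{\max}(M)\ge t]\le N(e\mu_+/t)^t$ for $t\ge\mu_+$.
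\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:screen}]
Each event used below has probability at least $1-d^{-c}$. Let $S_0$ consist of the first $m$ columns of $S$. By concentration on the sphere, we may assume that $|v_i\cdot v_{i'}|\le d^{-1/3}$ for $i<i'\le m$. The Gram matrices of the functions $T_{10q}\sigma_{v_i}$ and of the tensors $v_i^{\otimes(5q-1)}$ then have off-diagonal row sums at most $1/d$. Hence, for all $y\in\R^m$ and all unit $u$,
\begin{equation}\label{eq:gram}
\|T_{10q}S_0y\|=\Theta(|y|),\qquad\sum_{i\le m}|u\cdot v_i|^{10q-2}\le2 .
\end{equation}

(a). Except with probability $Cd^{-1/2}$, each of $v_1,\dots,v_d$ is at distance at least $d^{-2}$ from the span of the other $d-1$. As $\sigma_v-\sigma_{-v}=\sqrt2\,v\cdot x$, the range of $S$ contains all linear functions. Suppose $\|Sy\|\le1$. By~\eqref{eq:gram}, $y_i+y_{m+i}=O(1)$ for $i\le d$, and $y_i=O(1)$ for $d<i\le m$. The linear part of $Sy$ then gives $|\sum_{i\le d}(y_i-y_{m+i})v_i|=O(m)$. So $y_i-y_{m+i}=O(md^2)$, and $|y|\le d^{2q}$.

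(b). Write
\[
\cE=\cP^\perp\Pi_{<q}-\cP\,\Pi_{\ge q}+(\Pi_{\ge q}-T_q).
\]
Lemma~\ref{lem:pot}(c) handles the third term.

For the first term, apply Fact~\ref{fact:tropp} to the compressions of $S_0S_0^*$ to $\bigoplus_{\ell<q}\cH_\ell$ and to $\bigoplus_{q\le\ell<10q}\cH_\ell$. Both spaces have dimension at most $d^{10q}$. By~\eqref{eq:gamma}, the first compression has least eigenvalue at least $d^{1/2}/O(1)$, and the second has norm at most $20q$. Also $\|\Pi_{\ge10q}S_0\|\le\|T_{10q}S_0\|=O(1)$, so $\|\Pi_{\ge q}S_0\|=O(1)$. Thus every $h\in\bigoplus_{\ell<q}\cH_\ell$ equals $\Pi_{<q}S_0y$ for some $y$ with $|y|=O(d^{-1/4}\|h\|)$, and
\[
\|\cP^\perp h\|\le\|h-S_0y\|=\|\Pi_{\ge q}S_0y\|=O(d^{-1/4}\|h\|).
\]
This applies to $h=\Pi_{<q}D\sigma_u[z]$.

For the second term, let $h=\Pi_{\ge q}D\sigma_u[z]$ with $|z|=1$. This is an even function, so $\cP h$ is its projection onto the span of the even parts of $\sigma_{v_1},\dots,\sigma_{v_m}$. Their Gram matrix dominates that of the $T_{10q}\sigma_{v_i}$. Hence $\|\cP h\|^2=O(\sum_{i\le m}\langle h,\sigma_{v_i}\rangle^2)$. With $s=u\cdot v$, Lemma~\ref{lem:pot}(c) and~\eqref{eq:phi} give
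\[
\langle h,\sigma_v\rangle=z\cdot\big(F_q'(s)v-(sF_q'(s)-F_q(s))u\big)=O\big(|s|^{q-1}+d^{-(q-1)/2}\big).
\]
Since $md^{1-q}=O(d^{-1/2})$, it remains to show that $\sum_{i\le m}(u\cdot v_i)^{2q-2}=O(d^{-1/2})$ for all unit $u\in V$ at once. The mean of this sum obeys the bound. The sum equals $\langle M,u^{\otimes(2q-2)}\rangle$, where $M=\sum_i\bar v_i^{\otimes(2q-2)}$ and $\bar v_i$ is the projection of $v_i$ onto $V$. By independence,
\[
\E|M-\E M|^2\le m\,\E|\bar v_1|^{4q-4}=O\big(m(k/d)^{2q-2}\big)\le d^{-3}.
\]
So $|M-\E M|\le1/d$ except with probability $1/d$.

(c). We have $\cE g=(I-T_q)g-\cP g$. Therefore $T_{10q}\cE g=T_{10q}S_0y$ for some $y$, and $|y|=O(\|\cE g\|)$ by~\eqref{eq:gram}. The potential of this part is $\sum_iy_i\Psi^{10q}_{v_i}$. Its $C^2$ norm is at most $8|y|$, by Lemma~\ref{lem:pot}(a) and~\eqref{eq:gram}. On each great circle, the potential of $(I-T_{10q})\cE g$ is a trigonometric polynomial of degree below $10q$ that is bounded by $\|\cE g\|$. Bernstein's inequality bounds its first two derivatives by $(10q)^2\|\cE g\|$. By homogeneity, this bounds its gradient and Hessian.

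(d). For fixed $h$, the vector $(\hat A-A)h$ is the sum of two sums of independent centered terms. Hence $\E\|(\hat A-A)h\|^2\le2\langle h,Ah\rangle$. Let $h_\tau=e^{-\tau A}f$, so that $\int_0^\infty2\langle h_\tau,Ah_\tau\rangle\,d\tau\le\|f\|^2\le k^2$. Since $e^{-\tau\hat A}$ is a contraction, Duhamel's formula and Cauchy--Schwarz give, for every $\tau_*$,
\begin{equation}\label{eq:duhamel}
\E\sup_{\tau\le\tau_*}\|e^{-\tau\hat A}f-h_\tau\|\le\int_0^{\tau_*}\E\|(\hat A-A)h_\tau\|\,d\tau\le k\sqrt{\tau_*}.
\end{equation}
Take $\tau_*=\tau_0=d^{1-3p}$ and apply Markov's inequality.

(e). Take $\tau_*=d^{-1/4}$ in~\eqref{eq:duhamel}. By Markov's inequality we may assume that the supremum is at most $d^{-0.06}$. Let $\tau_0/d\le\tau\le\tau_*$. By~\eqref{eq:gamma}, $\gamma_\ell\tau\ge d^{1/3}$ for every $\ell<p$ with $e_\ell>0$, and $\gamma_\ell\tau\le1/d$ for $\ell\ge q$. By Lemma~\ref{lem:pot}(c),
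\[
h_\tau=\sum_{p\le\ell<q}e^{-\gamma_\ell\tau}(T_\ell-T_{\ell+1})f+T_qf+O(kd^{-1/2}).
\]
This proves (e) up to time $\tau_*$. At that time $\gamma_\ell\tau_*\ge d^{1/5}$ for even $\ell<q$, so $h_{\tau_*}=T_qf+O(kd^{-1/2})$. By (b), $\cP^\perp f=T_qf+O(kd^{-1/4})$. Since $\|e^{-\tau\hat A}f-\cP^\perp f\|$ is nonincreasing, (e) holds for $\tau\ge\tau_*$ with $\vartheta_\ell=0$ for $\ell<q$.
\end{proof}

\subsection{Motion of the Conductor}

\begin{proof}[Proof of Lemma~\ref{lem:track}]
For conductor nodes write $a_i=\alpha y_i$ and $\theta_i=v_i/\alpha+z_i$. Let $g=\fel-f$, so that $\|g\|=\tO(1)$. Note also that $T=\tO(1)$.

Work first on the maximal initial interval on which $|y|\le\alpha^{-0.1}$ and all $|z_i|\le1$. There $\|r\|=\tO(\alpha^{-0.1})$, and so $|z_i|=\tO(\alpha^{0.8})$. By homogeneity and the Lipschitz property of $\sigma_\theta$,
\[
\|a_i\sigma_{\theta_i}-y_i\sigma_{v_i}\|\le\alpha|y_i||z_i|,\qquad|\alpha R_r(\theta_i)-R_r(v_i)|\le\alpha\|r\||z_i| .
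\]
Therefore
\begin{equation}\label{eq:y}
r=Sy+g+\tO(\alpha^{1.7}),\qquad\alpha^2\dot y=-S^*(Sy+g)+\tO(\alpha^{1.7}).
\end{equation}
Since $y(0)=0$ and $S^*S\succeq d^{-4q}I$, we get $|y|=\tO(1)$. So the interval is all of $[0,t_1]$. Repeating the estimates gives $\|r\|=\tO(1)$ and $|z_i|=\tO(\alpha)$, and improves both errors in~\eqref{eq:y} to $\tO(\alpha^2)$.

Now $\|\dot g\|=\tO(1)$. The vector $h=Sy+\cP g$ lies in the range of $S$, where $\hat A\succeq d^{-4q}I$. It satisfies $\dot h=-\alpha^{-2}\hat Ah+\tO(1)$ and $h(0)=-\cP f+\tO(\alpha^4)$. Hence $h(t)=-e^{-t\hat A/\alpha^2}\cP f+\tO(\alpha^2)$. Adding $\cP^\perp g$ gives~\eqref{eq:track}.

For an electron, Euler's identity $\theta\cdot\nabla R_r(\theta)=R_r(\theta)$ gives $\frac d{dt}(a_i^2-|\theta_i|^2)=\tO(\alpha^{10})$ when $|\theta_i|\ge\alpha^{10}$. When $|\theta_i|<\alpha^{10}$, the derivatives of $a_i^2$ and $|\theta_i|^2$ obey this bound separately. Finally, $|\dot a_i|+|\dot\theta_i|\le\tO(|a_i|+|\theta_i|)+2\alpha^{10}$, and Gronwall's inequality gives the bound on the motion up to time $\alpha$.
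\end{proof}

\section{Capture of Electrons}\label{app:capture}

\begin{proof}[Proof of Lemma~\ref{lem:capture}]
Fix $j$. Write $F=F_p$ and $\Gamma=d^{(p-1)/2}$. Let $Z_0=20\sqrt{\log d}$ and $Z=q^{C_0}Z_0$, where $C_0$ is a large absolute constant, independent of $C_1,C_2,C_3$. Since $\log d\le100p\,d^{1/(100p)}$, we have $Z^p=O(d^{0.01})$.

\medskip\noindent\emph{Step 1: a background trajectory.}
Let $\clip$ denote truncation to $[-Z_0,Z_0]$, and consider in $\R^d$ the equation
\begin{equation}\label{eq:bg}
\frac{d\bar X}{d\xi}=\Gamma\kappa_j\sum_lb_lF'\Big(\frac{\clip(\bar X\cdot w_l)}{\sqrt d}\Big)w_l .
\end{equation}
The vector field is odd. By Lemma~\ref{lem:pot}(c),~\eqref{eq:phi} and $\|W\|^2\le K$, there is $\Lambda=O(Z_0^{p-2})$, not depending on $C_0$, such that the field is $\Lambda$-Lipschitz and bounded by $k\Lambda Z_0$. Let $\cG$ be the set of starting points for which
\begin{equation}\label{eq:G}
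\max_l|\bar X(\xi)\cdot w_l|\le Z_0\quad\text{and}\quad\big||\bar X(\xi)|-\sqrt d\big|\le d^{1/6}\qquad\text{for all }0\le\xi\le1/\Lambda .
\end{equation}
This set is symmetric about the origin.

We claim that $\cG$ has standard Gaussian measure at least $1/2$. For $\xi\le1/\Lambda$, the number $\bar X(\xi)\cdot w_l$ is an odd $e$-Lipschitz function of $\bar X(0)$, so it has mean zero. By Gaussian concentration, it exceeds $Z_0/2$ in absolute value with probability at most $2e^{-Z_0^2/(8e^2)}\le2d^{-6}$. Take a union bound over $l$ and over $d+1$ equally spaced times, between which $\bar X$ moves by at most $kZ_0/d$. The second condition in~\eqref{eq:G} follows from the concentration of $|\bar X(0)|$, since the total motion is at most $kZ_0\le d^{1/6}/2$.

By symmetry, the Gaussian measure of the translate $\cG+Zw_j$ is
\[
e^{-Z^2/2}\,\E\big[\mathbf 1_{\cG}(x)\cosh(Zw_j\cdot x)\big]\ge\tfrac12e^{-Z^2/2}=\tfrac12d^{-200q^{2C_0}} .
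\]
By the choice of $n$, with probability at least $1-e^{-d}$ some electron has $\sign(a)=\kappa_j$ and $\theta(0)/\beta\in\cG+Zw_j$. We take a union bound over $j$ and assume that the initialization is good. The rest of the proof is deterministic. We follow this electron $(a,\theta)$, and let $\bar X$ solve~\eqref{eq:bg} from $\theta(0)/\beta-Zw_j$.

\medskip\noindent\emph{Step 2: the force.}
Put $\tau=t/\alpha^2$ and $g_\tau=e^{-\tau\hat A}f$. By Lemma~\ref{lem:track}, for $t\le\alpha$ we have $|a|/\alpha\in[\frac12,2]$ and, as long as $|\theta|\ge\alpha^4$,
\begin{equation}\label{eq:test}
\dot\theta=a\big(\nabla R_{g_\tau}(\theta)+\tO(\alpha^2)\big).
\end{equation}
Let $u=\theta/|\theta|$, $u_l=u\cdot w_l$ and $\bar s=\max_l|u_l|+d^{-1/2}$. For $\ell\le q$, the potential of $\Pi_\ell f$ has gradient $O(k\bar s^{\ell-1})$ at $u$, by~\eqref{eq:geg}. Let $\tau\le\tau_0$. By~\eqref{eq:gamma}, $\gamma_\ell\tau=O(d^{-1/2})$ for $\ell\ge p$, and $\gamma_\ell\tau=O(d^{-p-1/2})$ for $\ell\ge2p$. Since $d^{-p}\le d^{-1/2}\bar s^{p-1}$, Theorem~\ref{thm:screen}(d) gives
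\begin{equation}\label{eq:force}
\frac{\dot\theta}{|a|}=\kappa_j\sum_lb_lF'(u_l)w_l-\mu u+O(kd^{-1/2}\bar s^{p-1})+\sum_{\ell<p,\ e_\ell>0}O\big(k\bar s^{\ell-1}e^{-\gamma_\ell\tau}\big),
\end{equation}
where $\mu=\kappa_j\sum_lb_l\big(u_lF'(u_l)-F(u_l)\big)$. Use the clock $\varsigma=\tau/\tau_0$. The scale $\beta$ was chosen so that $\frac d{d\varsigma}(\theta/\beta)$ equals $\Gamma|a|/\alpha$ times the right side of~\eqref{eq:force}.

\medskip\noindent\emph{Step 3: the low degrees vanish before the electron moves.}
As long as $\theta/\beta$ is within distance $1$ of its start, $d^{-1/2}\le\bar s\le3Z/\sqrt d$. Its speed in the clock $\varsigma$ is then at most
\[
O(kZ^p)\Big(1+\sum_{\ell<p,\ e_\ell>0}d^{(p-\ell)/2}e^{-\gamma_\ell\tau_0\varsigma}\Big).
\]
In this sum $\gamma_\ell\tau_0=\Theta(d^{\,p-\ell-1/2})$ and $p-\ell\ge2$. So the distance travelled up to $\varsigma=1/d$ is $O(kZ^pd^{-1/2})<1$. For $\varsigma\ge1/d$ the exponentials are at most $\exp(-d^{1/3})$, and the last sum in~\eqref{eq:force} is absorbed by the term before it.

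\medskip\noindent\emph{Step 4: the fall towards $w_j$.}
We first remove the radial term. For $\varsigma\ge1/d$ write $\theta=\beta\lambda X$, where $\lambda=1$ at $\varsigma=1/d$ and $\frac d{dt}\log\lambda=-|a|\mu/|\theta|$. Start a new clock $\xi$ at that moment, with $d\xi=\frac{|a|}{\alpha\lambda}d\varsigma$. Then
\begin{equation}\label{eq:X}
\frac{dX}{d\xi}=\Gamma\Big(\kappa_j\sum_lb_lF'\Big(\frac{X\cdot w_l}{|X|}\Big)w_l+O(kd^{-1/2}\bar s^{p-1})\Big),\qquad\frac{d\log\lambda}{d\xi}=-\frac{\Gamma\mu}{|X|}.
\end{equation}
Put $Y=X-\bar X$, $y=Y\cdot w_j$ and $s=u_j$. Initially $|Y-Zw_j|\le1$. We continue for as long as
\begin{equation}\label{eq:boot}
\varsigma\le1,\quad\xi\le\frac1\Lambda,\quad|\log\lambda|\le p,\quad y\ge\frac Z2,\quad|Y-yw_j|\le\frac{\delta y}{10},\quad s\le1-\frac\delta{100},
\end{equation}
and show that only the last inequality can become tight.

We begin with some geometric consequences of~\eqref{eq:G} and~\eqref{eq:boot}. We have $Z_0\le\delta y/1000$ and $|\bar X\cdot Y|\le y|\bar X|/2$. So $|X|\ge\sqrt d/2$, and in particular $|\theta|>\alpha^4$. Also
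\[
s\ge(1-\delta/1000)\,y/|X|,\qquad|X|\le2\sqrt d+(1+\delta/400)\,y .
\]
Since $s\le1-\delta/100$, these imply
\begin{equation}\label{eq:sizes}
y\le\frac{1000\sqrt d}\delta,\qquad s\ge\frac{\delta y}{4000\sqrt d},\qquad\frac{|Y|}{|X|}\le2s,\qquad\omega\le q^{-C_0/2}s .
\end{equation}
For $l\ne j$ we have $|X\cdot w_l|\le Z_0+(1-\delta+\delta/10)y$. So the interval $I=\{s':|s'|\le(1-\delta/2)s\}$ contains $u_l$ for all $l\neq j$, and $\bar s\le2s$. It also contains $\bar X\cdot w_l/|X|$ and $\bar X\cdot w_l/\sqrt d$ for all $l$. For $s'\in I$ we have $|s'|+\omega\le(1-\delta/4)s$, and $e^{-\delta p/4}=\rho^{3/4}$. Thus Lemma~\ref{lem:pot}(c),~\eqref{eq:coef} and~\eqref{eq:phi} give
\begin{gather}
F'(s)\ge\tfrac12\varphi_p'(s)\gtrsim s^{p-1},\qquad|sF'(s)-F(s)|\le3F'(s),\label{eq:own}\\
|F^{(i)}(s')|\lesssim\rho^{3/4}s^{p-2}(|s'|+\omega)^{2-i}\qquad(s'\in I,\ i=0,1,2).\label{eq:others}
\end{gather}

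Now subtract~\eqref{eq:bg} from~\eqref{eq:X}. The clipping is inactive, so $dY/d\xi=\Gamma\big(|b_j|F'(s)w_j+\kappa_j(B_1+B_2+B_3)\big)$, where
\begin{align*}
B_1&=\sum_{l\ne j}b_l\Big[F'\Big(\frac{X\cdot w_l}{|X|}\Big)-F'\Big(\frac{\bar X\cdot w_l}{|X|}\Big)\Big]w_l,\\
B_2&=\sum_{l}b_l\Big[F'\Big(\frac{\bar X\cdot w_l}{|X|}\Big)-F'\Big(\frac{\bar X\cdot w_l}{\sqrt d}\Big)\Big]w_l,\\
B_3&=-b_jF'\Big(\frac{\bar X\cdot w_j}{|X|}\Big)w_j+O(kd^{-1/2}s^{p-1}).
\end{align*}
By~\eqref{eq:others}, $|B_1|\le\|W\|^2\sup_I|F''|\,|Y|/|X|\lesssim\rho^{3/4}s^{p-1}$, with no factor of $k$. The same bound holds for $B_3$. Next,
\[
\Big|\frac1{|X|}-\frac1{\sqrt d}\Big|\le\frac{d^{1/6}+|Y|}{|X|\sqrt d}\le4sd^{-1/3},
\]
so $|B_2|=O(kZ_0d^{-1/3}s^{p-1})\le\rho s^{p-1}$. By~\eqref{eq:own},
\[
\frac{dY}{d\xi}=\Gamma|b_j|F'(s)\,(w_j+z)\qquad\text{with }|z|\le\delta/20 .
\]
This velocity lies in the convex cone defined by the fifth inequality of~\eqref{eq:boot}. So $Y$ stays strictly inside that cone, and
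\[
\frac{dy}{d\xi}\ge\tfrac12\Gamma|b_j|F'(s)\ge q^{-Cq}y^{p-1},
\]
by~\eqref{eq:sizes} and~\eqref{eq:own}, with $C$ independent of $C_0$. Hence $y$ increases, and $\xi\le q^{Cq}Z^{2-p}$ throughout. For $C_0$ large, this is less than both $1/\Lambda$ and $e^{-p}/4$.

It remains to control $\lambda$. We have $\sum_l(|u_l|+\omega)^2\lesssim s^2+kZ_0^2/d\lesssim s$. So~\eqref{eq:own} and~\eqref{eq:others} give $|\mu|\le4|b_j|F'(s)$. Therefore $|d\log\lambda/d\xi|\le16d^{-1/2}\,dy/d\xi$, and $|\log\lambda|\le16000/\delta<p$ by~\eqref{eq:sizes}. Finally, $\varsigma\le1/d+2e^p\xi<1$. Thus the electron reaches $\cK_j$, with $|\theta|>\alpha^4$, at some time $\tau\in[\tau_0/d,\tau_0]$.

\medskip\noindent\emph{Step 5: the electron stays in the cap.}
From now until $t=\alpha$ we use~\eqref{eq:test} with Theorem~\ref{thm:screen}(e). On the sphere, the potential of $\kappa_j(T_\ell-T_{\ell+1})f$ is $c_\ell\kappa_j\sum_lb_lu_l^\ell$. Any three unit vectors satisfy
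\begin{equation}\label{eq:three}
(u\cdot w)^2+(u\cdot w')^2\le1+|w\cdot w'| .
\end{equation}
So on $\cK_j$ we have $u_l^2\le1-\delta/2$ for $l\ne j$. For even $\ell\ge p$ it follows that
\[
\sum_{l\ne j}|u_l|^{\ell-1}\le2Ke^{-\delta\ell/4},\qquad|b_j|u_j^\ell\ge e^{-\delta\ell/99}/K .
\]
Hence this potential is at least $\frac12c_\ell|b_j|u_j^\ell$ on $\cK_j$. On the boundary of $\cK_j$, its derivative along the inward tangent vector $w_j-u_ju$ is at least $\frac12\ell c_\ell|b_j|u_j^{\ell-1}(1-u_j^2)$. So every degree contributes with the right sign. The degree $q$ has weight $1$, and both of its contributions are $\gtrsim\rho^{1/8}$, which exceeds the error $d^{-1/20}+\tO(\alpha^2)$. Therefore $|\theta|$ increases and $u$ cannot leave $\cK_j$.
\end{proof}

\section{Convergence of the Screened Dynamics}\label{app:neutral}

\begin{proof}[Proof of Lemma~\ref{lem:neutral}]
Lemma~\ref{lem:track} covers $t\le\alpha$, so let $t\ge\alpha$. In this proof $i$ ranges over electrons and $u_i=\theta_i/|\theta_i|$. Terms with $\theta_i=0$ are read as zero. We abbreviate $\varphi=\varphi_q$, $\psi=\psi_q$ and $\Psi=\Psi^q$.

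Let $R$ be the potential of $\cP^\perp(\fel-f)$. It is $C^2$ away from the origin. It is even, because $\cP^\perp$ annihilates linear functions. As long as the electrons have $|a_i|,|\theta_i|\le2$, Lemma~\ref{lem:track} and Theorem~\ref{thm:screen}(a) give $r=\cP^\perp(\fel-f)+\tO(\alpha^2)$. Lemma~\ref{lem:track} also gives $0\le|a_i|-|\theta_i|\le2\alpha$ and $0\le|a_i||\theta_i|-|\theta_i|^2\le\alpha^2$. Hence
\begin{equation}\label{eq:bal}
\dot\theta_i=-\sign(a_i)\,|\theta_i|\,\nabla R(\theta_i)+\tO(\alpha).
\end{equation}
This holds also when $|\theta_i|<\alpha^{10}$, since both sides are then $\tO(\alpha)$.

\medskip\noindent\emph{Step 1: test charges and clusters.}
Define unit vectors $U_j(t)$ by
\[
U_j(\alpha)=w_j,\qquad\dot U_j=-\kappa_j(I-U_jU_j^T)\nabla R(U_j),
\]
and let $U$ be the matrix with rows $U_j$. Let $\chi_j(u)\in[0,1]$ be a smooth function of $(u\cdot w_j)^2$ that equals $1$ above $1-\delta/8$ and $0$ below $1-\delta/4$, with first two derivatives $O(1)$. Put
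\begin{gather*}
Q_j=\sum_{i:\,\sign(a_i)=\kappa_j}|\theta_i|^2\chi_j(u_i),\qquad
D_i=\min\Big\{\sqrt{\delta/3}\,|\theta_i|,\ \min_{j:\,\kappa_j=\sign(a_i)}\dist(\theta_i,\R U_j)\Big\},\\
\Delta=\max_j\max\big\{\big|Q_j-|b_j|\big|,\ |U_j-w_j|\big\}.
\end{gather*}
Let $U^\perp$ be obtained by projecting each row of $U$ onto $V^\perp$. We work on the maximal interval starting at $\alpha$ on which all $|a_i|,|\theta_i|\le2$ and
\[
\text{(H1)}\ \ D_i\le\alpha^{3/4},\qquad
\text{(H2)}\ \ \|U-W\|\le\rho,\ \ \|U^\perp\|\le d^{-1/6},\qquad
\text{(H3)}\ \ Q_j\le|b_j|+\rho .
\]
All of these are strict at time $\alpha$, and we show that they stay strict. If $|\theta_i|\ge1$, then by (H1) and (H2) electron $i$ is counted fully in some $Q_j$, so $|\theta_i|^2\le1+\rho$. Thus $|a_i|,|\theta_i|<2$. Steps 3--5 treat (H1)--(H3).

Let $\phi$ be an even function from the sphere to a normed space, with supremum and Lipschitz constant at most $1$. For each sign $\kappa$,
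\begin{equation}\label{eq:cluster}
\sum_{i:\,\sign(a_i)=\kappa}|\theta_i|^2\phi(u_i)=\sum_{j:\,\kappa_j=\kappa}Q_j\,\phi(U_j)+\tO(\alpha^{3/4}).
\end{equation}
Indeed, the $\chi_j$ have disjoint supports by~\eqref{eq:three}. So $\phi(u)-\sum_{j:\kappa_j=\kappa}\chi_j(u)\phi(U_j)$ is bounded and $O(1)$-Lipschitz, and it vanishes at $\pm U_j$ when $\kappa_j=\kappa$. Its value at $u_i$ is therefore $O(D_i/|\theta_i|)$.

\medskip\noindent\emph{Step 2: the shape of the potential.}
The map $u\mapsto R_{\cP^\perp\sigma_u}=\Psi_u+R_{\cE\sigma_u}$ is even. By Lemma~\ref{lem:pot} and Theorem~\ref{thm:screen}(c), its supremum and Lipschitz constant in the $C^2$ norm are $O(1)$. So~\eqref{eq:cluster} gives
\begin{equation}\label{eq:R}
R=\sum_l\kappa_l\big(Q_l\Psi_{U_l}-|b_l|\Psi_{w_l}\big)+E,\qquad\|E\|_{C^2}=O(\|\cE g\|)+\tO(\alpha^{3/4}),
\end{equation}
where $g=\sum_l\kappa_l(Q_l\sigma_{U_l}-|b_l|\sigma_{w_l})$.

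By Theorem~\ref{thm:screen}(b) and~\eqref{eq:holder}, $\|\cE D\sigma_u\|=O(d^{-1/12})$ whenever $u$ is within $Cd^{-1/6}$ of a unit vector of $V$. Integrating along the arc from $w_l$ to $U_l$ gives $\|\cE(\sigma_{U_l}-\sigma_{w_l})\|=O(d^{-1/12}\Delta)$. Integrating from the unit vector of $V$ nearest to $U_l$ gives $\|\cE\sigma_{U_l}\|=O(d^{-1/4})$. Since $k\le d^{1/20}$,
\begin{equation}\label{eq:E}
\|E\|_{C^2}=O\big(\min\{d^{-1/5},\,d^{-1/30}\Delta\}\big)+\tO(\alpha^{3/4}).
\end{equation}

Define $\cC_j=\{u\in S^{d-1}:(u\cdot U_j)^2>1-\delta/3\}$. These sets have disjoint closures, by~\eqref{eq:three} and (H2), and $\cK_j\subset\cC_j$. If $u\notin\cC_l$, then $|u\cdot U_l|$ and $|u\cdot w_l|$ are at most $e^{-\delta/6}+\rho$. Since $\|W\|^2\le K$ and $\|U\|^2\le4K$, every unit vector $u$ satisfies
\begin{equation}\label{eq:cross}
\sum_{l:\,u\notin\cC_l}\big(|u\cdot U_l|^{q-2}+|u\cdot w_l|^{q-2}\big)\lesssim\rho^2 .
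\end{equation}
Combining~\eqref{eq:R}--\eqref{eq:cross} with Lemma~\ref{lem:pot}(a),(b) gives two facts.
\begin{enumerate}
\item[(F1)] Outside all the sets $\cC_j$, we have $|\nabla R|\lesssim\rho$.
\item[(F2)] On the closure of $\cC_j$, we have $R=\kappa_j(Q_j-|b_j|)\Psi_{U_j}+E_j$, where $|\nabla E_j|+\|\nabla^2E_j\|\lesssim\rho$.
\end{enumerate}

\medskip\noindent\emph{Step 3: the clusters stay tight.}
We claim that $\dot D_i\le O_*(\rho)D_i+\tO(\alpha)$ almost everywhere. Since $D_i$ is a minimum of finitely many Lipschitz functions, it suffices to bound the derivative of one that attains the minimum, at times when $D_i>0$.

Suppose $D_i=\sqrt{\delta/3}\,|\theta_i|$. Then $u_i$ lies in no $\cC_j$ with $\kappa_j=\sign(a_i)$. By~\eqref{eq:bal},
\[
\tfrac d{dt}|\theta_i|=-\sign(a_i)R(u_i)|\theta_i|+\tO(\alpha).
\]
If $u_i$ lies in no $\cC_j$ at all, use (F1). Otherwise $u_i\in\cC_j$ with $\kappa_j=-\sign(a_i)$. Then $-\sign(a_i)R(u_i)=(Q_j-|b_j|)\varphi(u_i\cdot U_j)+O_*(\rho)\le O_*(\rho)$, by (F2) and (H3).

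Suppose instead that $D_i=\dist(\theta_i,\R U_j)$ with $\kappa_j=\sign(a_i)$. Then $u_i$ lies in the closure of $\cC_j$. Write $\theta_i=hU_j+z$ with $z\perp U_j$, so that $D_i=|z|$. The field $v(\theta)=-\kappa_j|\theta|\nabla R(\theta)$ is odd and positively homogeneous, and $\dot U_j$ is the tangential part of $v(U_j)$. Therefore
\[
\tfrac12\tfrac d{dt}|z|^2=z\cdot(\dot\theta_i-h\dot U_j)=z\cdot\big(v(\theta_i)-v(hU_j)\big)+\tO(\alpha)|z| .
\]
Split $v$ according to (F2). The part coming from $E_j$ is $O_*(\rho)$-Lipschitz on the segment from $hU_j$ to $\theta_i$, so it contributes $O_*(\rho)|z|^2$. By Lemma~\ref{lem:pot}(a), the other part contributes exactly $(Q_j-|b_j|)\,\psi(u_i\cdot U_j)\,|z|^2$. This is at most $\rho|z|^2$ by (H3), and the claim follows.

Since $D_i(\alpha)\le\alpha$ and $O_*(\rho)T\le0.1\log(1/\alpha)$, Gronwall's inequality gives $D_i=\tO(\alpha^{0.9})$. So (H1) stays strict.

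\medskip\noindent\emph{Step 4: the test charges stay near the protons.}
The gradient of $\Psi_{U_j}$ at $U_j$ is radial. So~\eqref{eq:R} gives
\begin{align}
\dot U_j={}&-\Lambda_j\Big(U_j-w_j-\tfrac12|U_j-w_j|^2U_j\Big)\notag\\
&+\kappa_j(I-U_jU_j^T)\Big[\sum_{l\ne j}\kappa_l\big(|b_l|\varphi'(U_j\cdot w_l)w_l-Q_l\varphi'(U_j\cdot U_l)U_l\big)-\nabla E(U_j)\Big],\label{eq:U}
\end{align}
where $\Lambda_j=|b_j|\varphi'(U_j\cdot w_j)$ satisfies $1\lesssim\Lambda_j\le1$. In matrix form,
\[
\dot U=-\mathrm{diag}(\Lambda_j)(U-W)+MW+M'U+N .
\]
Here $N$ collects the terms in $\nabla E$, so $\|N\|=O(\sqrt k\,d^{-1/5})=O(d^{-7/40})$. The remaining multiples of $U_j$ in row $j$ are placed on the diagonal of $M'$. Applying~\eqref{eq:cross} at $u=U_j$ and at $u=w_l$ shows that all absolute row and column sums of $M$ and $M'$ are $O_*(\rho^2)$. Hence $\|M\|,\|M'\|\lesssim\rho^2$, and Duhamel's formula gives $\|U-W\|\lesssim\rho^2$.

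Projecting the rows onto $V^\perp$ removes $W$. So $U^\perp$ solves a linear equation with matrix $-\mathrm{diag}(\Lambda_j)+M'$, forcing of norm at most $\|N\|$, and initial value zero. Thus $\|U^\perp\|=O(d^{-7/40})$. Since $7/40>1/6$, (H2) stays strict.

\medskip\noindent\emph{Step 5: the charges do not overshoot.}
Let $\Omega_j(\theta)=|\theta|^2\chi_j(\theta/|\theta|)$. Differentiate $Q_j$ using~\eqref{eq:bal}, and apply~\eqref{eq:cluster} to the even function $\nabla\Omega_j\cdot\nabla R$, whose supremum and Lipschitz constant are $\tO(1)$. This function equals $2R(U_j)$ at $U_j$ and vanishes at the other $U_l$. Hence
\begin{equation}\label{eq:Q}
\dot Q_j=-2Q_j\,\kappa_jR(U_j)+\tO(\alpha^{3/4}).
\end{equation}
We have $0\le\varphi(1)-\varphi(U_j\cdot w_j)\le|U_j-w_j|^2$. So~\eqref{eq:R}--\eqref{eq:cross} give
\[
\kappa_jR(U_j)=\varphi(1)(Q_j-|b_j|)+O_*(\rho^2),\qquad\varphi(1)\gtrsim1 .
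\]
Thus $Q_j$ decreases when it exceeds $|b_j|+\rho/2$, and (H3) stays strict. It also increases when it lies in $[|b_j|/4,3|b_j|/4]$. This closes the continuity argument, so all the bounds above hold up to time $t_1$. From now on let $t_1=T$.

\medskip\noindent\emph{Step 6: every cluster becomes charged.}
Follow the electron $(a,\theta)$ that Lemma~\ref{lem:capture} provides for $w_j$, for as long as $Q_j\le|b_j|/2$. Recall that $|a|\ge\max\{|\theta|,\alpha/2\}$. While $u=\theta/|\theta|\in\cK_j$ and $|\theta|\ge\alpha^4$, the definition of an approximate flow, (F2) and Lemma~\ref{lem:pot}(b) give
\[
\dot\theta/|a|=(|b_j|-Q_j)\nabla\Psi_{w_j}(u)+O_*(\rho).
\]
With $s=u\cdot w_j$, the radial component of $\nabla\Psi_{w_j}(u)$ is $\varphi(s)\gtrsim\rho^{1/8}$. On the boundary of $\cK_j$, its inward component is $\varphi'(s)\sqrt{1-s^2}\gtrsim\rho^{1/8}$. So $u$ stays in $\cK_j$, and $\frac d{dt}\log|\theta|\gtrsim\rho^{1/8}$. Since $\alpha^4\le|\theta|\le2$ and $T\ge\rho^{-1/2}\log(1/\alpha)$, this cannot last until time $T/2$. Hence $Q_j$ reaches $|b_j|/2$ before then. By Step 5, $Q_j\ge|b_j|/2$ on $[T/2,T]$ for every $j$.

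\medskip\noindent\emph{Step 7: exponential convergence.}
For $l\ne j$, the gradient formula in Lemma~\ref{lem:pot}(a) and~\eqref{eq:phi} give
\[
\big|\nabla\big(Q_l\Psi_{U_l}-|b_l|\Psi_{w_l}\big)(U_j)\big|\lesssim\Delta\big(|U_j\cdot U_l|^{q-2}+|U_j\cdot w_l|^{q-2}\big).
\]
By~\eqref{eq:cross}, the sum over $l\ne j$ is $O_*(\rho^2\Delta)$. We insert this,~\eqref{eq:E} and $|U_j-w_j|^2\le\rho\Delta$ into~\eqref{eq:U} and~\eqref{eq:Q}, and obtain
\begin{align*}
\tfrac d{dt}(U_j-w_j)&=-\Lambda_j(U_j-w_j)+O_*(\rho\Delta)+\tO(\alpha^{3/4}),\\
\tfrac d{dt}(Q_j-|b_j|)&=-2\varphi(1)Q_j\,(Q_j-|b_j|)+O_*(\rho\Delta)+\tO(\alpha^{3/4}).
\end{align*}
On $[T/2,T]$ both damping coefficients are $\gtrsim1$. So $\dot\Delta\le-\lambda_0\Delta+\tO(\alpha^{3/4})$ almost everywhere on this interval, with $\lambda_0\gtrsim1$. Since $e^{-\lambda_0T/2}\le\alpha$, we get $\Delta(T)=\tO(\alpha^{3/4})$.

Applying~\eqref{eq:cluster} to $u\mapsto\cP^\perp\sigma_u$ gives $r=\cP^\perp g+\tO(\alpha^{3/4})$, and $\|g\|\le2k\Delta$. So $L=\tO(\alpha^{3/2})\le\alpha$ at time $T$. Now consider an electron with $|\theta_i|\ge\alpha^{2/3}$. By (H1) it is within $\tO(\alpha^{3/4})$ of a line $\R w_j$ with $\kappa_j=\sign(a_i)$. It is assigned to that line, and it is counted with weight $1$ in $Q_j$ and in no other $Q_l$. The remaining electrons are within $\alpha^{2/3}$ of the origin, and their total absolute charge is $\tO(\alpha^{4/3})$. Hence the charges assigned to $\R w_j$ sum to $\kappa_jQ_j+\tO(\alpha^{4/3})=b_j+\tO(\alpha^{3/4})$.
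\end{proof}

\end{document}
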